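# Calderón–Zygmund theory for fully nonlinear equations with arbitrary gradient degeneracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that $|F(D^2u)|\le g$ is known only where $|Du|>t$. We prove that Caffarelli's $C^{1,\alpha}$ and $W^{2,p}$ estimates hold on $\{|Du|>\kappa t\}$, for every $\kappa>1$, with constants independent of $t$. It follows that solutions of $\sigma(|Du|)F(D^2u)=f$ are $C^1$ for every degeneracy law $\sigma$, with no Dini condition. For convex $F$ and $\sigma(t)=t^\gamma$, we obtain the full Calderón–Zygmund estimate: $f\in L^p$ implies $|Du|^\gamma Du\in W^{1,p}$, for $n<p<\infty$. We apply these results to free transmission problems with variable exponents. We also show that uniqueness fails for the Dirichlet problem for $|Du|^\gamma\Delta u=f$.

## 1. Introduction

Throughout, $n\ge2$, $F(0)=0$, and
$$\mathcal M^-(X-Y)\le F(X)-F(Y)\le \mathcal M^+(X-Y),$$
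where $\mathcal M^\pm$ are the Pucci operators with constants $\lambda\le\Lambda$. Fix $\alpha_F\in(0,1]$ and $C_F$ such that every solution of $F(D^2h)=0$ in $B_1$ satisfies
$$\|h\|_{C^{1,\alpha_F}(B_{1/2})}\le C_F\|h\|_{L^\infty(B_1)}.$$
There is always a choice depending only on $n,\lambda,\Lambda$. If $F$ is convex or concave, one can take $\alpha_F=1$.

We ask how much of the uniformly elliptic theory survives for
$$a(x,u,Du)\,F(D^2u)=f(x),\tag{1.1}$$
when $a$ vanishes with the gradient and may be discontinuous.

### Previously known results

*Power laws.* For $a=|Du|^\gamma$ and bounded $f$, Imbert and Silvestre [IS1] proved $C^{1,\alpha}$ regularity. Araújo, Ricarte and Teixeira [ART] found the optimal exponent. Variable exponents and free transmission problems were treated in [BPRT, HPRS], and Jesus [J] obtained pointwise exponents. Kim and Lee [KL] recently treated $f\in L^p$, $p>n$. For the borderline Lorentz space $L^{n,1}$ they obtained a log-Lipschitz estimate.

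*General laws.* For $a=\sigma(|Du|)$, Andrade, Pellegrino, Pimentel and Teixeira [APPT] proved $C^1$ regularity when the inverse function $\sigma^{-1}$ is Dini continuous. This condition excludes $\sigma(t)=e^{-1/t}$. It is still assumed in recent work such as [HMZ].

*Second derivatives.* Byun, Kim and Oh [BKO] proved a $W^{1,\delta}$-type estimate for $|Du|^\gamma Du$ with a small universal $\delta>0$. I know of no earlier analogue of Caffarelli's $W^{2,p}$ theorem for these equations.

*Equations that hold only where the gradient is large.* Hölder and Harnack estimates are due to Imbert and Silvestre [IS2] and Mooney [M]. For variational problems, Colombo and Figalli [CF] proved continuity of the gradient outside the degeneracy set.

### New results

The main theorem assumes no equation at all where the gradient is small. The viscosity formulation is given in Section 2.

**Theorem 1.** *Let $n<p<\infty$, $t>0$ and $\kappa>1$. Let $u\in C(B_2)$ be a bounded viscosity solution of*
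$$|F(D^2u)|\le g\quad\text{where }|Du|>t,$$
*with $g\in L^p(B_2)$. Put $N=\|u\|_{L^\infty(B_2)}+\|g\|_{L^p(B_2)}$. Then $u$ is locally Lipschitz. The set $\Omega$ of points of $B_{1/2}$ at which $u$ is differentiable with $|Du|>\kappa t$ is open. Moreover:*

**(a)** *Let $W=(|Du|-\kappa t)\,Du/|Du|$ in $\Omega$ and $W=0$ elsewhere. If $0<\alpha<\alpha_F$ and $\alpha\le1-n/p$, then*
$$[W]_{C^\alpha(B_{1/2})}\le CN.$$

**(b)** *If $F$ is convex or concave, then $u\in W^{2,p}_{\rm loc}(\Omega)$ and*
$$\|D^2u\|_{L^p(\Omega)}\le CN.$$

**(c)** *If $F$ is convex or concave, then $u=v+w$ in $B_{1/2}$, where*
$$\|v\|_{W^{2,p}(B_{1/2})}\le CN,\qquad \|w\|_{W^{1,\infty}(B_{1/2})}\le Ct.$$

*The constants depend only on $n,\lambda,\Lambda,p,\kappa$, and in (a) on $\alpha,\alpha_F,C_F$. They do not depend on $t$.*

One cannot take $\kappa=1$ (Remark 5.2).

For (1.1), suppose that $a\ge\sigma(|Du|)$, where $\sigma:(0,\infty)\to(0,\infty)$ is any continuous nondecreasing function. After replacing $f$ by $|f|$, solutions satisfy
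$$\sigma(|Du|)\,|F(D^2u)|\le f.\tag{1.2}$$
This means that $\sigma(|D\varphi|)F(D^2\varphi)\ge-f$ wherever a function $\varphi\in C^2$ with nonzero gradient touches $u$ from above, and that the same expression is $\le f$ wherever it touches from below.

**Theorem 2.** *Let $u\in C(B_2)$ be bounded and satisfy (1.2), with $0\le f\in C(B_2)$.*

**(a)** *Then $u\in C^1(B_2)$. For $x\in B_1$ and $0<s\le1$, define $\mu(s)\geq 0$ by*
$$\mu(s)\,\sigma(\mu(s))=\|f\|_{L^{n,1}(B_s(x))}.$$
*For $0<\alpha<\alpha_F$ and $r\le1/2$,*
$$\operatorname*{osc}_{B_r(x)}Du\le Cr^\alpha\|u\|_{L^\infty(B_2)}+C\sup_{r\le s\le1}\Big(\frac rs\Big)^{\alpha}\mu(s).\tag{1.3}$$

**(b)** *Let $F$ be convex or concave, $f\in L^p(B_2)$, $n<p<\infty$ and $\kappa>1$. With $L=\|Du\|_{L^\infty(B_{1/2})}$,*
$$\big\|\sigma(|Du|/\kappa)\,D^2u\big\|_{L^p(B_{1/2}\cap\{Du\ne0\})}\le C\big(\sigma(L)\|u\|_{L^\infty(B_2)}+\|f\|_{L^p(B_2)}\big).$$

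*These constants do not depend on $\sigma$. In particular, for $\sigma(t)=t^\gamma$ with $\gamma>0$, part (b) gives*
$$\big\||Du|^\gamma Du\big\|_{W^{1,p}(B_{1/2})}\le C_\gamma\big(\|u\|_{L^\infty(B_2)}^{1+\gamma}+\|f\|_{L^p(B_2)}\big).\tag{1.4}$$

Part (a) removes the Dini condition of [APPT]. It also improves the log-Lipschitz estimate of [KL], for operators independent of $x$, to a gradient continuity estimate. For power laws it recovers the optimal exponents of [ART, KL].

The function $\mu$ is the correct modulus. For $F=\operatorname{tr}$ and $f=1$, the convex one-dimensional solution satisfies $\int_0^{|u'(x_1)|}\sigma=|x_1|$. Hence $\mu(cr)\le |u'(r)|$ with $c=c(n)>0$. For $\sigma(t)=e^{-1/t}$ and bounded $f$, the optimal modulus is therefore $1/\log(1/r)$.

We next consider the free transmission problem of [J].

**Corollary 3.** *Let $u\in C(B_2)$ be a bounded viscosity solution of*
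$$|Du|^{\beta(x,u,Du)}F(D^2u)=f,$$
*with $f$ bounded and continuous. Assume only that $0\le\beta(x,s,\xi)\le b(x)$, with $b$ bounded.*

**(a)** *Suppose that $b(x)\le b(x_0)+A/\log(1/|x-x_0|)$ near $x_0\in B_1$. Then $|Du(x)-Du(x_0)|\le C|x-x_0|^\alpha$ near $x_0$, whenever $0<\alpha<\alpha_F$ and $\alpha\le1/(1+b(x_0))$.*

**(b)** *Suppose that $F$ is convex or concave, $b$ is log-Hölder continuous, and $\inf b>0$. Then*
$$|Du|^{b(x)}D^2u\in L^p(B_{1/2}\cap\{Du\ne0\})\quad\text{for every }p<\infty.$$

With $b=\max_i\beta_i$, part (a) gives the pointwise exponent of [J] under a weaker, one-sided hypothesis.

Uniqueness, in contrast, does not survive the degeneracy. It holds when $f$ has a strict sign, by comparison arguments as in [BD]. Counterexamples are known when first-order terms are added [BBSSS, Example 4.2]. I know of no earlier counterexample for the model equation itself.

**Theorem 4.** *For every $n\ge2$ and $\gamma>0$, there are a smooth bounded domain $U\subset\mathbb R^n$ and $f\in C(\overline U)$ such that $|Du|^\gamma\Delta u=f$ has two distinct viscosity solutions in $C(\overline U)$ with the same boundary values.*

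### Method and scope

Section 3 uses known ideas: the Ishii–Lions method [IL], the compactness argument of [IS1], correctors as in [CCKS, KL], and a small perturbation argument in the spirit of [S]. Section 4 proves a Liouville theorem, which yields the threshold $\kappa>1$. It uses a geometric observation from [CE].

The main new step is in Section 5. At each point we stop at the scale where $Du$ oscillates by a large multiple of $t$. At those scales we glue solutions of $F=0$ into a single function $v$. The error $F(D^2v)$ is bounded in norm by the data plus a small multiple of $D^2v$, so Caffarelli's estimate absorbs it.

We do not obtain Hessian estimates for $p\le n$. The results do not address the $C^{p'}$ conjecture for the variational $p$-Laplacian.

## 2. Preliminaries

A constant is *universal* if it depends only on $n,\lambda,\Lambda$.

Let $H\subset\mathbb R^n$ be a closed ball of radius $t>0$, with any centre. We call it the *hole*. Let $0\le g\in L^p$, $p>n$.

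**Definition.** A continuous function $u$ belongs to $S(g,H)$ if the following holds for every $x_0$ and every $\varphi\in W^{2,p}$ near $x_0$ with $D\varphi(x_0)\notin H$.

- If $u-\varphi$ has a local maximum at $x_0$, then $\operatorname{ess\,limsup}_{x\to x_0}(F(D^2\varphi)+g)\ge0$.
- If $u-\varphi$ has a local minimum at $x_0$, then $\operatorname{ess\,liminf}_{x\to x_0}(F(D^2\varphi)-g)\le0$.

The hypothesis of Theorem 1 is $u\in S(g,\overline B_t)$.

We call $u$ *nondegenerate* in an open set if it is $C^1$ there and these inequalities hold for all test functions. In that case $u\in S(g,H')$ there for every hole $H'$.

Define
$$E(x,r)=\frac1r\min_{\ell\text{ affine}}\|u-\ell\|_{L^\infty(B_r(x))},$$
$$G(x,r)=\|g\|_{L^{n,1}(B_r(x))},\qquad G_q(x,r)=r^{1-n/q}\|g\|_{L^q(B_r(x))}.$$
Let $\xi(x,r)$ be the slope of a minimizing $\ell$. If $|u-\ell|\le\eta r$ in $B_r(x)$ for some affine $\ell$, and $B_s(y)\subset B_r(x)$, then
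$$E(y,s)+|\xi(y,s)-D\ell|\le3\eta r/s.\tag{2.1}$$

For $Z>0$, the rescaled function $(u-\ell)(x+r\,\cdot)/(rZ)$ belongs to a class of the same kind. Its hole is $(H-D\ell)/Z$, and $G,G_q$ are divided by $Z$. Its operator $X\mapsto(r/Z)F(ZX/r)$ has the same $\lambda,\Lambda,\alpha_F,C_F$ and the same convexity.

We use the following known facts.

**(K1)** For $0\le g\in L^p(B_2)$, there is a nonnegative $\phi\in W^{2,p}_{\rm loc}(B_2)\cap C(\overline B_2)$ with $\mathcal M^+(D^2\phi)=-g$ and zero boundary values. It is $C^2$ if $g$ is smooth [CC, CCKS]. There are universal $m\in(1,n)$ and $C_0$ such that
$$\|\phi\|_{L^\infty}\le C_0\|g\|_{L^m},\qquad\|D\phi\|_{L^\infty(B_1)}\le C_0\|g\|_{L^{n,1}}.$$
These two estimates come from [E] and [DKM], respectively.

**(K2)** For $q>n$, $G\le C_qG_q$. For $0<\theta<1$, Hardy's inequality gives (see [DKM])
$$\sum_{k\ge0}G_m(x,\theta^kr)\le C_\theta\, G(x,r).$$

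**(K3)** The Dirichlet problem for $F(D^2h)=0$ in a ball, with continuous data, has a unique solution. Its modulus of continuity is controlled by the data and the ellipticity constants [CC].

**(K4)** If the viscosity inequalities for $F(D^2u)=0$ hold for all test gradients except one fixed vector, then $F(D^2u)=0$ [IS1, Lemma 6].

**(K5)** If $F$ is convex or concave, solutions of $F(D^2h)=0$ satisfy the interior Evans–Krylov $C^{2,\bar\alpha}$ estimate, with universal $\bar\alpha>0$. Moreover, for $v\in C^2$ and $p>n$,
$$\|D^2v\|_{L^p(B_{1/2})}\le C\big(\|v\|_{L^\infty(B_1)}+\|F(D^2v)\|_{L^p(B_1)}\big).$$
See [CC, Chapters 6 and 7].

**Lemma 2.1.** *If $g$ is continuous, it suffices to use $C^2$ test functions in the definition of $S(g,H)$.*

*Proof.* Suppose that $\varphi\in W^{2,p}$ violates the first condition at $x_0$. After adding a small multiple of $|x-x_0|^2$, the maximum is strict, and $F(D^2\varphi)+g\le-\varepsilon$ a.e. near the closure of a small ball $B$ centred at $x_0$.

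Let $\varphi_j$ be mollifications of $\varphi$. The continuous functions $(F(D^2\varphi_j)+g+\varepsilon)_+$ tend to zero in $L^p(B)$. Choose smooth majorants $g_j$ with the same property, and solve $\mathcal M^+(D^2\phi_j)=-g_j$ in $B$ by (K1).

The $C^2$ functions $\psi_j=\varphi_j+\phi_j$ satisfy $F(D^2\psi_j)+g\le-\varepsilon$ and converge to $\varphi$ in $C^1$ near $x_0$. For large $j$, the function $u-\psi_j$ has a local maximum at a point where $D\psi_j\notin H$. This is a contradiction. The second condition is symmetric. ∎

A *subsolution outside $H$* is a continuous function satisfying the subsolution inequality for $F=0$ for all $C^2$ test functions whose gradient at the contact point is outside $H$. Supersolutions outside $H$ are defined in the same way.

**Lemma 2.2.** *Let $u\in S(g,H)$ in $B_1$. Let $H'$ be the closed ball concentric with $H$ of radius $t+C_0\|g\|_{L^{n,1}}$. There is a function $\phi$, with $0\le\phi\le C_0\|g\|_{L^m}$, such that $u-\phi$ is a subsolution and $u+\phi$ is a supersolution outside $H'$.*

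*Proof.* Extend $g$ by zero and take $\phi$ from (K1). If $\psi$ touches $u-\phi$ from above with $D\psi\notin H'$, then $D(\psi+\phi)\notin H$ at the contact point. Also,
$$F(D^2\psi+D^2\phi)+g\le F(D^2\psi)\quad\text{a.e.}$$
Hence $F(D^2\psi)\ge0$ at that point. The other case is symmetric. ∎

These lemmas give the following *stability property*. Suppose $u_j\in S(g_j,H)$ for operators $F_j$. If $u_j\to u$ and $F_j\to F$ locally uniformly, and $g_j\to0$ in $L^q_{\rm loc}$ for some $q>n$, then $u\in S(0,H)$.

**Lemma 2.3.** *Let $u^-$ be a subsolution and $u^+$ a supersolution outside $H$. Let $\omega,\chi\in C^2$, and suppose that*
$$u^-(x)-u^+(y)-\omega(|x-y|)-\chi(x)$$
*has a local maximum at $(x,y)$, where $x-y=se$, $s>0$ and $|e|=1$. If $\omega'(s)e$ and $\omega'(s)e+D\chi(x)$ lie outside $H$, then*
$$\mathcal M^+(D^2\chi(x))+4\lambda\min\{\omega''(s),0\}\ge0.$$

*Proof.* Apply the theorem on sums [CIL, Theorem 3.2] to $u^--\chi$ and $u^+$. Since the complement of $H$ is open, for each $\varepsilon>0$ we obtain matrices with
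$$F(X+D^2\chi)\ge0\ge F(Y),\qquad X\le Y,\qquad(X-Y)e\cdot e\le4\omega''(s)+\varepsilon.$$
Therefore $0\le\mathcal M^+(D^2\chi)+\lambda\operatorname{tr}(X-Y)$. Let $\varepsilon\to0$. ∎

## 3. Excess decay and the Lipschitz estimate

In this section $u\in S(g,H)$, and $t$ is the radius of $H$.

**Lemma 3.1.** *For every $\varepsilon>0$ there is $\delta=\delta(\varepsilon,n,\lambda,\Lambda)>0$ with the following property. Suppose that $|u|\le1$ in $B_1$ and $\|g\|_{L^m(B_1)}\le\delta$. Suppose also that the enlarged hole $H'$ either has radius at most $\delta$, or has distance at least $1/\delta$ from the origin. Then there is a solution of $F(D^2h)=0$ in $B_{1/2}$ with $|u-h|\le\varepsilon$.*

*Proof.* Let $u^\pm=u\pm\phi$ be as in Lemma 2.2, and let $a\in B_{3/4}$. On the set $|x-a|\le\frac1{10}$, $s=|x-y|\le\frac1{10}$, consider
$$\Phi(x,y)=u^-(x)-u^+(y)-L(s-s^2)-200|x-a|^2.$$
For $L$ at least a universal $L_0$, we have $\Phi\le0$ on the boundary and on $\{s=0\}$. The two gradients in Lemma 2.3 then lie in the annulus $\{L/2\le|\xi|\le2L\}$. If $\delta$ is small, $H'$ misses this annulus for $L=L_0$ or for $L=8L_0$.

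With that choice, a positive maximum would give $400n\Lambda-8\lambda L\ge0$, which is false for large $L_0$. Taking $x=a$ gives
$$u(a)-u(y)\le8L_0|a-y|+2C_0\delta\qquad(|a-y|\le\tfrac1{10}).\tag{3.1}$$

Suppose the lemma fails for a sequence $u_j,F_j$ with $\delta_j\to0$. By (3.1), along a subsequence $u_j\to U$ uniformly on $\overline B_{1/2}$. We may assume that $F_j\to F_\infty$ locally uniformly, and that the sets $H_j'$ either shrink to a point or leave every compact set.

Lemma 2.2 shows that $U$ satisfies the viscosity inequalities for $F_\infty=0$ for all test gradients except at most one. By (K4), $F_\infty(D^2U)=0$. By (K3), the solutions of $F_j(D^2h_j)=0$ in $B_{1/2}$ with boundary values $U$ converge uniformly to $U$. This is a contradiction. ∎

Rescaling with $Z=E+(G_m+C_0G+t)/\delta$, we obtain a solution of $F(D^2h)=0$ in $B_{r/2}(x)$ such that
$$\|u-h\|_{L^\infty(B_{r/2}(x))}\le r\big(\varepsilon E(x,r)+C_\varepsilon(G(x,r)+t)\big).\tag{3.2}$$

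**Lemma 3.2.** *For $0<\alpha<\alpha_F$, there are $\theta\in(0,\frac14)$ and $K$ such that the following hold, with all quantities on the right evaluated at $(x,r)$.*

1. $E(x,\theta r)\le\theta^\alpha\max\{E,\,K(G+t)\}$.
2. *If $\operatorname{dist}(\xi(x,r),H)\ge K(E+G)$, then $E(x,\theta r)\le\theta^\alpha\max\{E,\,KG_m\}$.*

*Proof.* Under the hypotheses of Lemma 3.1, with $\varepsilon\le1$, the tangent plane of $h$ at the origin gives $E(0,\theta)\le C\theta^{\alpha_F}+\varepsilon/\theta$. Choose $\theta$, and then $\varepsilon$, so that this is at most $\theta^\alpha$. This fixes $\delta$.

For (1), rescale with $Z=\max\{E,K(G+t)\}$. For (2), rescale with $Z=\max\{E,G_m/\delta\}$; the case $Z=0$ is trivial. Since $G_m\le CG$, a large $K$ ensures the first alternative of Lemma 3.1 in case (1), and the second in case (2). ∎

Let $n<q\le p$, and let $\alpha<\alpha_F$ satisfy $\alpha\le1-n/q$. Then $G(x,s)\le C(s/r)^\alpha G_q(x,r)$ for $s\le r$. Iterating part (1) gives
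$$E(x,s)\le C(s/r)^\alpha\,(E+G_q)(x,r)+Ct\qquad(0<s\le r).\tag{3.3}$$
If $u$ is nondegenerate in $B_r(x)$, we may let $t\to0$ in (3.3) and vary the centre. Campanato's characterization then gives
$$r^\alpha[Du]_{C^\alpha(B_{r/2}(x))}\le C\,(E+G_q)(x,r).\tag{3.4}$$

**Lemma 3.3.** *There is a universal $C_1$ with the following property. Suppose that $\eta>0$, $\ell$ is affine, and*
$$|u-\ell|\le\eta r\ \text{ in }B_r(x),\qquad G(x,r)\le\eta,\qquad\operatorname{dist}(D\ell,H)\ge C_1\eta.$$
*Then $u$ is nondegenerate in $B_{r/2}(x)$, and $|Du-D\ell|\le C_1\eta/2$ there.*

*Proof.* Use a universal $\alpha$ in Lemma 3.2. Fix $y\in B_{r/2}(x)$. Put $r_k=\theta^kr/2$, $E_k=E(y,r_k)$ and $\xi_k=\xi(y,r_k)$. By (2.1),
$$E_0+|\xi_0-D\ell|\le C\eta,\qquad|\xi_{k+1}-\xi_k|\le CE_k.$$
Suppose that Lemma 3.2(2) applies at all steps $j<k$. Then $E_{j+1}\le\theta^\alpha E_j+KG_m(y,r_j)$ for these $j$, and (K2) gives
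$$\sum_{j\le k}E_j+|\xi_k-D\ell|\le C\eta.$$
Here $C$ is independent of $k$ and $C_1$. If $C_1$ is large, Lemma 3.2(2) therefore applies at step $k$, and hence at every step.

Since $g\in L^p$, we have $G(y,r_k)\to0$ uniformly in $y$. The recursion then gives $E_k\to0$ and
$$\sum_{j\ge k}E_j\le C\big(E_k+G(y,r_k)\big)\to0,$$
both uniformly in $y$. Thus $u\in C^1(B_{r/2}(x))$, with $Du(y)=\lim\xi_k$ and $|Du-D\ell|\le C_1\eta/2$. At a contact point, every test function has gradient $Du\notin H$. ∎

**Lemma 3.4.** *The function $u$ is locally Lipschitz. For a universal $C$,*
$$\|Du-\xi(x,r)\|_{L^\infty(B_{r/2}(x))}\le C\big(E(x,r)+G(x,r)+t\big).$$

*Proof.* Put $\xi=\xi(x,r)$. Fix $y\in B_{r/2}(x)$, and let $r_k=2^{-k-1}r$ and $\xi_k=\xi(y,r_k)$. By Lemma 3.2(1), there is a universal multiple $\eta$ of $E(x,r)+G(x,r)+t$ such that
$$E(y,r_k)+G(y,r_k)+t\le\eta\quad\text{for all }k.$$
By (2.1), $|\xi_0-\xi|\le C\eta$ and $|\xi_{k+1}-\xi_k|\le C\eta$.

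Let $k\le\infty$ be the first index with $\operatorname{dist}(\xi_k,H)\ge C_1\eta$. All earlier slopes lie in one ball of radius $t+C_1\eta$. Hence $|\xi_j-\xi|\le C\eta$ for every finite $j\le k$, however large $k$ is.

If $k<\infty$, Lemma 3.3 gives $|Du(y)-\xi|\le C\eta$. If $k=\infty$, then
$$|u(z)-u(y)-\xi\cdot(z-y)|\le C\eta r_j\quad\text{in }B_{r_j}(y),\text{ for all }j.$$
In both cases the pointwise Lipschitz constant of $u(z)-\xi\cdot z$ at $y$ is at most $C\eta$. This holds at every point of a convex set, which proves the lemma. ∎

This is why no Dini condition is needed. While the slopes stay near the hole, their increments do not have to be summed. Once they leave it, the equation is uniformly elliptic.

## 4. A Liouville theorem, and the proof of Theorem 1(a)

**Proposition 4.1.** *Let $u\in S(0,\overline B_t)$ in $\mathbb R^n$ have Lipschitz constant $L$, where $t<L<\infty$. Then $u$ is affine.*

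*Proof.* Let $u_R(x)=(u(Rx)-u(0))/R$. Along a sequence $R\to\infty$, these functions converge locally uniformly to an $L$-Lipschitz function $U$. By stability, $U\in S(0,\overline B_t)$ for a limit operator.

*Step 1: $U$ attains the slope $L$.* Put $\varepsilon=\lambda/(n\Lambda)$ and $s_0=\varepsilon/2$. We claim that $U(x)-U(y)=Ls_0$ for some pair with $|x-y|=s_0$.

If not, there is $\delta\in(0,(L-t)/4)$ such that, for all large $R$ in the sequence,
$$u_R(x)-u_R(y)\le Ls_0-\delta\qquad(|x|\le2,\ |x-y|=s_0).$$
For $a\in B_1$, consider
$$\Phi(x,y)=u_R(x)-u_R(y)-Ls+\delta(s+s^2)-\delta\varepsilon|x-a|^2$$
on the set $|x-a|\le1$, $s=|x-y|\le s_0$. It is nonpositive when $s=0$, when $s=s_0$, and when $|x-a|=1$.

At a positive maximum, the gradients in Lemma 2.3 have length at least $L-4\delta>t$. That lemma gives $2n\Lambda\delta\varepsilon-8\lambda\delta\ge0$, which is false. Thus $\Phi\le0$.

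Taking $x=a$ shows that $u$ is $(L-\delta)$-Lipschitz in $B_R$. Since $R$ is arbitrarily large, this contradicts the definition of $L$.

*Step 2: the slope is attained from every point.* Put $\omega(s)=Ls+(s-s_0)^2$ and
$$z(x)=\max_y\,\big[U(x)-U(y)-\omega(|x-y|)\big].$$
The function $z$ is continuous and nonpositive, and it vanishes somewhere by Step 1.

Suppose $z\not\equiv0$. Choose a closed ball $\overline B_\rho(a)$ that meets $\{z=0\}$ at a single boundary point $x_1$. For large $k$, the function $\psi=e^{-k|x-a|^2}-e^{-k\rho^2}$ satisfies $\mathcal M^-(D^2\psi)>0$ in $B'=B_{\rho/2}(x_1)$.

For small $\delta$, the function $z+\delta\psi$ is negative on $\partial B'$ and zero at $x_1$. It therefore has an interior maximum at a point $x$ with $z(x)\ge-\delta$. A corresponding maximizer $y$ satisfies $\big||x-y|-s_0\big|\le\sqrt\delta$.

Apply Lemma 2.3 with $\chi=-\delta\psi$. Both gradients have length at least $L-C\sqrt\delta>t$. We obtain $\mathcal M^-(D^2\psi(x))\le0$, a contradiction. Hence $z\equiv0$.

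*Step 3: conclusion.* Step 2 also applies to $-U$. So there are points $x_k$, $k\in\mathbb Z$, with
$$|x_{k+1}-x_k|=s_0,\qquad U(x_k)=U(x_0)+Lks_0.$$
The Lipschitz bound forces $x_k=x_0+ks_0e$ for a unit vector $e$. Letting $k\to\pm\infty$ in $|U(x)-U(x_k)|\le L|x-x_k|$ shows that $U$ is affine with gradient $Le$.

Consequently, Lemma 3.3 applies to $u$ in $B_R$ with $D\ell=Le$ and $\eta=\eta_R\to0$. It gives $Du\equiv Le$. ∎

**Lemma 4.2.** *Let $\kappa>1$, $M\ge1$ and $n<q\le p$. There is $c=c(\kappa,M,q,n,\lambda,\Lambda)\in(0,\frac12)$ with the following property. Suppose that $u\in S(g,\overline B_t)$ in $B_r(x)$, and that*
$$(E+G_q)(x,r)\le Mt.$$
*If $u$ is differentiable at $x$ and $|Du(x)|\ge\kappa t$, then $u$ is nondegenerate in $B_{cr}(x)$.*

*Proof.* Normalize so that $x=0$ and $r=t=1$. If $|\xi(0,1)|$ is large in terms of $M$, Lemma 3.3 applies directly. Otherwise, Lemma 3.4 gives a uniform Lipschitz bound in $B_{1/2}$. We assume this from now on.

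Put $\eta=(\kappa-1)/C_1$ and
$$\Gamma(s)=\inf\big\{s^{-1}\|u-\ell\|_{L^\infty(B_s)}:\ \ell\text{ affine},\ |D\ell|\ge\kappa\big\}.$$
This function is continuous, and $\Gamma(s)\to0$ as $s\to0$. For $s$ below a fixed constant, $G(0,s)\le CMs^{1-n/q}\le\eta$. For such $s$, the inequality $\Gamma(s)<\eta$ implies nondegeneracy in $B_{s/2}$, by Lemma 3.3.

If the lemma fails, there are therefore solutions $u_j$ and radii $s_j\to0$ with $\Gamma_j(s_j)=\eta/2$. Put
$$U_j(y)=\frac{u_j(s_jy)-u_j(0)}{s_j}.$$
The rescaled right-hand sides tend to zero in $L^q$. By stability, a subsequence converges to a globally Lipschitz $U\in S(0,\overline B_1)$ in $\mathbb R^n$.

Each $U_j$ is nondegenerate in $B_{1/2}$. By (3.4), the convergence holds in $C^1$ near the origin, so $|DU(0)|\ge\kappa$. Proposition 4.1 shows that $U$ is affine. But then $\Gamma_j(s_j)\le\|U_j-U\|_{L^\infty(B_1)}\to0$, a contradiction. ∎

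**Proof of Theorem 1(a).** Local Lipschitz continuity is Lemma 3.4. Assume $N>0$, and put $r=\min\{1,(t/N)^{1/\alpha}\}$. For $x\in B_{1/2}$,
$$(E+G_p)(x,r)\le CNr^\alpha\le Ct.$$
This follows from (3.3) if $t\le N$, and it is immediate if $t>N$.

If $x\in\Omega$, Lemma 4.2 shows that $u$ is nondegenerate in $B_{cr}(x)$. Hence $\Omega$ is open. By (3.4), $[Du]_{C^\alpha(B_{cr/2}(x))}\le CN$. The map $\xi\mapsto(|\xi|-\kappa t)_+\xi/|\xi|$ is $1$-Lipschitz. Therefore
$$|W(x)-W(y)|\le CN|x-y|^\alpha\tag{4.1}$$
whenever $x,y\in B_{1/2}$ and $|x-y|<cr/2$. If neither point is in $\Omega$, both values are zero.

If $t>N$, then $r=1$, and subdividing segments finishes the proof.

If $t\le N$ and $cr/2\le s\le\frac12$, then (3.3) and Lemma 3.4 give
$$\operatorname*{ess\,osc}_{B_s(x)}Du\le C(Ns^\alpha+t)\le CNs^\alpha.$$
Since $W$ is continuous, (4.1) follows at the remaining distances. ∎

## 5. Filling the hole

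In this section $F$ is convex or concave. Put $q=(n+p)/2$ and $d(x)=1-|x|$.

**Proposition 5.1.** *Let $u\in S(g,H)$ in $B_2$, where $H$ has radius $t$. Let $N$ be as in Theorem 1. There are $v\in C^2(B_1)$ and a $1$-Lipschitz function $R$ on $B_1$, with $0<R\le d/2$, such that*
$$(E+G_q)(x,R(x))\le Ct,\qquad\|u-v\|_{W^{1,\infty}(B_1)}\le Ct,$$
$$\|d^2D^2v\|_{L^p(B_1)}+\|d^2\,t/R\|_{L^p(B_1)}\le C(N+t).$$
*Here $C=C(n,p,\lambda,\Lambda)$.*

*Proof.* Let $\varepsilon>0$ be small; it is fixed in Step 5. Constants written $C$ are independent of $\varepsilon$. Put $T=At$, where $A$ is large depending on $\varepsilon$ and $n,p,\lambda,\Lambda$.

Extend $g$ by zero, and let $g^*=(\mathsf M(g^q))^{1/q}$, where $\mathsf M$ is the Hardy–Littlewood maximal operator. Since $q<p$, we have $\|g^*\|_{L^p}\le CN$.

*Step 1: the stopping scale.* Define
$$\Psi(x,r)=\operatorname*{ess\,osc}_{B_r(x)}Du+G_q(x,r),$$
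$$R(x)=\sup\{r\le d(x)/2:\ \Psi(x,r)\le T\},\qquad\Theta(x)=\frac T{R(x)}.$$
By (3.3) and Lemma 3.4, $\Psi(x,r)\le C(Nr^\alpha+t)$ for a fixed $\alpha>0$. If $A$ is large, it follows that $R\ge\min\{d/2,r_*\}$ for some $r_*>0$ depending on $t$ and $N$. In particular, $d^2\Theta$ is bounded.

The quantity $\Psi$ is monotone under inclusion of balls, so $R$ is $1$-Lipschitz. Also,
$$(E+G_q)(x,R(x))\le\Psi(x,R(x))\le T.\tag{5.1}$$

*Step 2: the function $v$.* Choose a maximal family of points $x_j\in B_1$ for which the balls $B_{R_j/200}(x_j)$ are disjoint, where $R_j=R(x_j)$. Since $R$ is $1$-Lipschitz, the balls $B_{R_j/20}(x_j)$ cover $B_1$, and the balls $B_{R_j/2}(x_j)$ have bounded overlap.

Take a smooth partition of unity $\chi_j$, supported in $B_{R_j/10}(x_j)$, with $|D^k\chi_j|\le CR_j^{-k}$ for $k\le2$. By (3.2) and (5.1), if $A$ is large, there are solutions of $F(D^2h_j)=0$ in $B_{R_j/2}(x_j)$ with
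$$|u-h_j|\le R_j\big(2\varepsilon T+C_\varepsilon G_q(x_j,R_j)\big).\tag{5.2}$$
Set $v=\sum_j\chi_jh_j$. By (K5), $v\in C^2(B_1)$.

Fix $x$, write $R=R(x)$, and consider the indices $j$ with $x\in\operatorname{supp}\chi_j$. For these indices,
$$0.9R_j\le R\le1.1R_j,\qquad B_{R/4}(x)\subset B_{R_j/2}(x_j).$$
By (5.1), there is an affine $\ell$ with $|Du-D\ell|\le T$ a.e. and $|u-\ell|\le TR$ in $B_R(x)$.

Since $G_q(x_j,R_j)\le T$, estimate (5.2) gives $|h_j-\ell|\le C_\varepsilon TR$ in $B_{R/4}(x)$. Interior gradient estimates then give $|Dv(x)-D\ell|\le C_\varepsilon T$. Therefore
$$\|u-v\|_{W^{1,\infty}(B_1)}\le C_\varepsilon T.\tag{5.3}$$

*Step 3: $v$ almost solves the equation.* Keep the same $x$ and the same indices. Since $G_q(x_j,R_j)\le CRg^*(x)$, in $B_{R/4}(x)$ we have
$$|u-h_j|\le CR^2\eta,\qquad|h_j-\ell|\le CR^2(\Theta(x)+\eta),$$
where $\eta=\varepsilon\Theta(x)+C_\varepsilon g^*(x)$. The Evans–Krylov estimate gives
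$$R^{\bar\alpha}[D^2h_j]_{C^{\bar\alpha}(B_{R/8}(x))}\le C(\Theta(x)+\eta).$$
Let $w=h_j-h_k$ for two such indices. Interpolation on $B_{\tau R}(x)$, with $\tau\le1/8$, gives
$$\frac{|w(x)|}{R^2}+\frac{|Dw(x)|}R+|D^2w(x)|\le C\tau^{-2}\eta+C\tau^{\bar\alpha}(\Theta(x)+\eta).$$
Choose $\tau=\varepsilon^{1/(2+\bar\alpha)}$, and put $\vartheta=\bar\alpha/(2+\bar\alpha)$. Near $x$ we have $v-h_k=\sum_j\chi_j(h_j-h_k)$ and $F(D^2h_k)=0$. Hence
$$|F(D^2v)|\le C\varepsilon^\vartheta\,\Theta+C_\varepsilon g^*\quad\text{in }B_1.\tag{5.4}$$

*Step 4: the Hessian of $v$ controls the stopping scale.* If $R(x)\ge d(x)/20$, then $d(x)^2\Theta(x)\le20T$.

Suppose instead that $R=R(x)<d(x)/20$. Then $\Psi(x,2R)>T$, so Lemma 3.4 gives
$$T\le C(E+G_q)(x,4R)+Ct.$$
For large $A$, the last term is absorbed.

If $\operatorname{supp}\chi_j$ meets $B_{4R}(x)$, then $R_j\le6R$ and $B_{R_j}(x_j)\subset B_{11R}(x)$. Thus
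$$R_jG_q(x_j,R_j)=R_j^{2-n/q}\|g\|_{L^q(B_{R_j}(x_j))}\le CR^2g^*(x).$$
By (5.2), $|u-v|\le C\varepsilon TR+C_\varepsilon R^2g^*(x)$ in $B_{4R}(x)$. Morrey's inequality for $Dv$ now gives
$$E(x,4R)\le CR\Big(R^{-n}\int_{B_{4R}(x)}|D^2v|^q\Big)^{1/q}+C\varepsilon T+C_\varepsilon Rg^*(x).$$
For small $\varepsilon$, the term $C\varepsilon T$ is also absorbed. On $B_{4R}(x)$, the function $d$ is comparable to $d(x)$. In both cases we conclude that
$$d^2\Theta\le C\big[\mathsf M\big(1_{B_1}|d^2D^2v|^q\big)\big]^{1/q}+C_\varepsilon g^*+CT.\tag{5.5}$$

*Step 5: absorption.* Apply the $W^{2,p}$ estimate (K5) on a Whitney covering of $B_1$ by balls of radius comparable to $d$, and sum. This gives
$$\|d^2D^2v\|_{L^p(B_1)}\le C\|v\|_{L^\infty(B_1)}+C\|d^2F(D^2v)\|_{L^p(B_1)}.$$
By (5.3) and (5.4),
$$\|d^2D^2v\|_{L^p}\le C\varepsilon^\vartheta\|d^2\Theta\|_{L^p}+C_\varepsilon(N+T).$$
By (5.5) and the maximal theorem in $L^{p/q}$,
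$$\|d^2\Theta\|_{L^p}\le C\|d^2D^2v\|_{L^p}+C_\varepsilon(N+T).$$
The norm $\|d^2\Theta\|_{L^p}$ is finite by Step 1. Fix $\varepsilon$ small enough to absorb it. This also fixes $A$, and the proposition follows. ∎

If $u$ is nondegenerate in $B_2$, Proposition 5.1 applies for every $t>0$. Letting $t\to0$ gives $\|D^2u\|_{L^p(B_{1/2})}\le CN$. After subtracting an affine function and rescaling, we recover the classical estimate
$$\int_{B_{r/4}(x)}|D^2u|^p\le Cr^{n-p}E(x,r)^p+C\int_{B_r(x)}g^p\tag{5.6}$$
whenever $u$ is nondegenerate in $B_r(x)$.

**Proof of Theorem 1(b) and (c).** First suppose that $t>N$. For each $x\in\Omega$, Lemma 4.2 with $r=1$ gives nondegeneracy in $B_c(x)$. Cover $\Omega$ by a bounded number of balls $B_{c/4}(x)$ with $x\in\Omega$, and use (5.6). This proves (b). By Lemma 3.4, (c) holds with $v=0$.

Now suppose that $t\le N$. Part (c) follows from Proposition 5.1.

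For $x\in\Omega$, that proposition and Lemma 4.2 give nondegeneracy in $B_{cR(x)}(x)$. Since $R$ is comparable to $R(x)$ on $B_{R(x)/2}(x)$, estimate (5.6) gives
$$\int_{B_{cR(x)/4}(x)}|D^2u|^p\le C\int_{B_{R(x)/2}(x)}\big((t/R)^p+g^p\big).$$
Choose a maximal disjoint family of balls $B_{cR(x_i)/20}(x_i)$ with $x_i\in\Omega$. The corresponding balls on the left cover $\Omega$. Those on the right have bounded overlap and lie in $B_{3/4}$. Summing, and using Proposition 5.1, we obtain
$$\int_\Omega|D^2u|^p\le C(N+t)^p\le CN^p.\qquad∎$$

**Remark 5.2 (necessity of $\kappa>1$).** In the plane, let $u=\operatorname{Re}(z+z^{1+a})$, with $\frac12<a<1$ and the principal branch. This function is continuous, and it is harmonic off the negative real axis.

On that axis, both one-sided gradients have length $|1+(1+a)|z|^ae^{ia\pi}|$. This is at most $1$ near the origin. The gradient of a test function touching there lies in their convex hull. Thus $u\in S(0,\overline B_1)$ near the origin, for $F=\operatorname{tr}$.

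In the right half-plane, $|Du|>1$ and $|D^2u|=c|z|^{a-1}$. So (b) fails for $\kappa=1$ when $p\ge2/(1-a)$, and (a) fails when $\alpha>a$.

## 6. Degenerate equations

**Proof of Theorem 2(a).** By Lemma 2.1, locally $u\in S(f/\sigma(t),\overline B_t)$ for every $t>0$. On $B_s(x)$, any choice $t>\mu(s)$ gives $G(x,s)\le t$. Let $t\downarrow\mu(s)$ in Lemmas 3.2(1) and 3.4. We obtain
$$E(x,\theta s)\le\theta^\alpha\max\{E(x,s),\,2K\mu(s)\},$$
$$\operatorname*{ess\,osc}_{B_{s/2}(x)}Du\le C\big(E(x,s)+\mu(s)\big).$$
Iterate the first inequality from $s=1$, and then use the second with $s=2r$. This gives (1.3). Its right-hand side tends to zero with $r$, locally uniformly in $x$. After translating and rescaling, we conclude that $u\in C^1(B_2)$. ∎

**Proof of Theorem 2(b).** Since $u\in C^1$, Lemma 2.1 applied in the open set $\{|Du|>t\}$ shows that
$$u\in S(g_t,\overline B_t),\qquad g_t=\frac f{\sigma(|Du|)}\,1_{\{|Du|>t\}}.$$
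Theorem 1(b) gives
$$\int_{B_{1/2}\cap\{|Du|>\kappa t\}}|D^2u|^p\le C\|u\|_{L^\infty}^p+C\int_{B_2\cap\{|Du|>t\}}\frac{f^p}{\sigma(|Du|)^p}.$$
By monotone convergence, this also holds for $t=0$.

Let $\nu$ be the measure on $[0,\infty)$ with $\nu([0,s))=\sigma(s)^p$ for $s>0$. Integrate the inequality over $t\in[0,L)$ against $\nu$. Fubini's theorem gives
$$\int_{B_{1/2}\cap\{Du\ne0\}}\sigma(|Du|/\kappa)^p|D^2u|^p\le C\sigma(L)^p\|u\|_{L^\infty}^p+C\int_{B_2}f^p.$$

Now let $\sigma(t)=t^\gamma$. Lemma 3.4 gives $L\le C(\|u\|_{L^\infty}+\|f\|_{L^p}^{1/(1+\gamma)})$. The field $V=|Du|^\gamma Du$ is continuous, and $|DV|\le(1+\gamma)|Du|^\gamma|D^2u|$ on $\{V\ne0\}$.

Its truncations $(|V|-\varepsilon)_+V/|V|$ vanish near $\{V=0\}$. They are therefore bounded in $W^{1,p}(B_{1/2})$ by the right-hand side of (1.4). Let $\varepsilon\to0$. ∎

**Proof of Corollary 3.** Theorem 2 applies with $\sigma(t)=\min\{t,1\}^{\sup b}$, so $u\in C^1$.

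(a) On $B_s(x_0)$, with $s$ small, choose $t=s^\alpha$. For $|\xi|>t$,
$$|\xi|^{\beta}\ge t^{b(x)}\ge c\,t^{b(x_0)}.$$
Hence $u\in S(g,\overline B_t)$ in that ball, with $G(x_0,s)\le Cs\,t^{-b(x_0)}\le Cs^\alpha$. Lemma 3.2(1) gives
$$E(x_0,\theta s)\le\theta^\alpha\max\{E(x_0,s),\,Cs^\alpha\}.$$
Thus $E(x_0,s)\le Cs^\alpha$, and Lemma 3.4 proves (a).

(b) We may assume $p>n$. Put $w=\min\{|Du|,1\}$ and $b_0=\inf b$. For $t=2^{-k}$, $k\ge1$, we have $u\in S(g_t,\overline B_t)$ with $g_t=|f|\,w^{-b}1_{\{w>t\}}$.

Let $r=t^{b_0/2}/4$. Cover $B_{1/2}$ by balls $B_{r/2}(x_i)$, with $x_i\in B_{1/2}$, such that the balls $B_{2r}(x_i)$ have bounded overlap. Since $u$ is Lipschitz in $B_1$, the rescaled Theorem 1(b) gives
$$\int_{B_{r/2}(x_i)\cap\{|Du|>2t\}}|D^2u|^p\le Cr^{n-p}+C\int_{B_{2r}(x_i)}g_t^p.$$
By log-Hölder continuity, $t^{b(x)}$ is comparable to $t^{b(x_i)}$ on $B_{2r}(x_i)$. Multiply by $t^{pb(x_i)}$ and sum over $i$:
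$$\int_{B_{1/2}\cap\{|Du|>2t\}}t^{pb}|D^2u|^p\le Ct^{pb_0/2}+C\int_{B_1\cap\{w>t\}}|f|^p(t/w)^{pb}.$$
Now sum over $k$. The right-hand side is summable. The sum on the left dominates a multiple of $\int_{B_{1/2}\cap\{Du\neq0\}} w^{pb}|D^2u|^p$. Since $Du$ is bounded, (b) follows. ∎

## 7. Failure of uniqueness

**Proof of Theorem 4.**

*Step 1: a positive supersolution of the linearized equation.* In planar polar coordinates $(r,\theta)$, let
$$u=r^2\sin\tau,\qquad\phi=r^2\psi(\tau),\qquad\tau=k\theta,$$
where $k>2$ is an integer and $\psi$ is $\pi$-periodic. Then
$$\Delta u=(4-k^2)\sin\tau,\qquad|Du|^2=k^2r^2Q,\qquad Q=\cos^2\tau+4k^{-2}\sin^2\tau.$$
The linearization of $|Du|^\gamma\Delta u$, divided by $|Du|^\gamma$, is
$$\mathcal L\phi=\Delta\phi+\gamma\,\Delta u\,\frac{Du\cdot D\phi}{|Du|^2}.$$
A direct computation gives
$$\mathcal L\phi=\frac{k^2}{\omega}(\omega\psi')'+4(1-P)\psi,\qquad\omega=Q^{\gamma/2},\qquad P=\gamma\Big(1-\frac4{k^2}\Big)\frac{\sin^2\tau}Q.$$
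Let $I=(-\frac\pi2,\frac\pi2)$, and define
$$\lambda_k=\min\Big\{\int_I\omega\,(k^2\psi'^2+4P\psi^2):\ \psi\text{ is }\pi\text{-periodic},\ \int_I\omega\psi^2=1\Big\}.$$
There is a smooth positive minimizer $\psi_k$. For this choice, $\mathcal L\phi=(4-\lambda_k)\psi_k$.

We claim that $\lambda_k>4$ for large $k$. Suppose that $\lambda_k\le4$ along a sequence. Then $\int_I\omega\psi_k'^2\le4/k^2$, and $\omega\ge\cos^\gamma\tau$. So a subsequence of $\psi_k$ converges locally uniformly in $I$ to a constant $c$.

Also $\int_I\omega P\psi_k^2\le1$. The function $P$ is arbitrarily large near the endpoints of $I$, uniformly for large $k$. Hence no mass of $\omega\psi_k^2$ is lost there, and $c^2\int_I\cos^\gamma\tau=1$. Fatou's lemma now gives
$$\gamma\int_I\sin^2\tau\,\cos^{\gamma-2}\tau\,d\tau\le\int_I\cos^\gamma\tau\,d\tau.$$
For $\gamma\le1$, the left side is infinite. For $\gamma>1$, integration by parts shows that it equals $\frac\gamma{\gamma-1}\int_I\cos^\gamma\tau\,d\tau$. Both cases are impossible.

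Fix $k$ with $\lambda_k>4$. Then $\mathcal L\phi\le-c_0<0$ for $r>0$.

*Step 2: a subsolution above a solution.* If $n\ge3$, write $x=(x',x_n)$ and take $(r,\theta)$ to be the polar coordinates of $(|x'|-1,x_n)$. This changes $\mathcal L\phi$ by $O(r)$. In every dimension, for small $\rho>0$, the set $U=\{\phi<\rho\}$ is a smooth bounded domain. On $U\cap\{r>0\}$ we have $\mathcal L\phi\le-c_0/2$.

Define $f=|Du|^\gamma\Delta u$ for $r>0$, and $f=0$ for $r=0$. This function is continuous. Put
$$\underline u=u+\varepsilon(\rho-\phi).$$
We have $|D\phi|\le C|Du|$, and $\Delta u$ and $\Delta\phi$ are bounded. Hence, for small $\varepsilon$ and $r>0$,
$$|D\underline u|^\gamma\Delta\underline u-f=|Du|^\gamma\big(-\varepsilon\mathcal L\phi+O(\varepsilon^2)\big)>0.$$
Where $r=0$, we have $Du=D\underline u=0$ and $f=0$, so the viscosity conditions hold trivially. Thus $u$ is a solution and $\underline u$ is a subsolution. They agree on $\partial U$, and $\underline u>u$ in $U$.

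*Step 3: a second solution.* Let $y$ range over the centres of exterior tangent balls to $U$ of a fixed small radius $a$. Put
$$\overline u(x)=u(x)+A\min_y\big(a^{-n}-|x-y|^{-n}\big).$$
On $\overline U$, each function in the minimum has uniformly negative Laplacian and gradient bounded away from zero. Since $u\in C^{1,1}$, the function $\overline u$ is a supersolution for large $A$. The minimum is comparable to $\operatorname{dist}(x,\partial U)$. So for large $A$ we also have $\overline u\ge\underline u$, with equality on $\partial U$.

For $\delta>0$, consider
$$|Dv|^\gamma\Delta v=f+\delta(v-\underline u).$$
This equation is strictly proper, and it satisfies the comparison principle [CIL, Theorem 3.3]. The functions $\underline u$ and $\overline u$ are a subsolution and a supersolution of it. Perron's method [CIL, Theorem 4.1] gives a continuous solution $v_\delta$ between them.

By Theorem 2(a), a subsequence of $v_\delta$ converges locally uniformly as $\delta\to0$. The limit $v$ solves $|Dv|^\gamma\Delta v=f$ and satisfies $\underline u\le v\le\overline u$. Hence $v\in C(\overline U)$, $v=u$ on $\partial U$, and $v>u$ in $U$. ∎
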